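\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\SLE}{\operatorname{SLE}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Conj}{Conjecture}

\title{SLE and sliding walks:\\ a lattice model for every $\kappa$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Starting from Dub\'edat's observation that SLE has holomorphic martingales given by Schwarz--Christoffel maps, we define Markovian growth processes on the honeycomb lattice which have an exact discrete harmonic martingale. We prove that their driving functions converge to that of chordal $\SLE_\kappa$. Every positive $\kappa$ is obtained, apart from the classical values $4$ and $8$. This gives lattice models for all $\kappa<2$ and all $\kappa>8$.
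\end{abstract}

\section{Introduction}

Schramm's $\SLE_\kappa$ \cite{S} is defined for every $\kappa>0$, but the lattice models known to converge to it occupy a bounded range of parameters. The first examples were percolation ($\kappa=6$, \cite{Sm1}), loop-erased random walk and the uniform spanning tree ($\kappa=2,8$, \cite{LSW}), the harmonic explorer ($\kappa=4$, \cite{SS}) and the Ising model ($\kappa=3,16/3$, \cite{CDHKS}). Random walk loop soups give the loop ensembles with $8/3<\kappa\le4$ \cite{Lu}. Recent preprints on the random-cluster model cover $4\le\kappa<8$ \cite{ADHLM,O1,O2}.

Kassel and Wilson \cite{KW} raised the problem of finding discrete models for the values outside $[2,8]$. They conjectured that active spanning trees give $8<\kappa\le12$, and by duality $4/3\le\kappa<2$. A conjecture on the six-vertex model reaches $\kappa=12+8\sqrt2$ \cite{KMSW}, and Lawler \cite{L2} had earlier related Laplacian-$b$ walks to SLE by a heuristic argument. There are theorems for $\kappa>8$ on random planar maps, in the peanosphere sense \cite{GKMW}. As far as we know, no model on a fixed lattice has been proved to converge to $\SLE_\kappa$ for any $\kappa<2$ or $\kappa>8$.

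In \cite{D1}, Dub\'edat looked for holomorphic functions which turn the Loewner flow into a local martingale. He found Schwarz--Christoffel maps with angle $(1-4/\kappa)\pi$ at the tip. For $4<\kappa<8$ the image is a triangle, in which hitting probabilities are barycentric coordinates. For other $\kappa$ the image is unbounded, and the map need not be univalent. One property holds for all $\kappa$, however: each side of the boundary is sent into a straight line. This condition is linear and does not involve the direction of the boundary. It therefore has an exact lattice counterpart, however rough the boundary is.

Here we use this property to construct, for each $\kappa\ne4,8$, a lattice process which converges to $\SLE_\kappa$ (Theorem \ref{main}). With \cite{SS,LSW}, this gives a model for every $\kappa>0$. The process is a Markov chain on marked domains. Its transition probabilities are computed from the hitting probabilities of a random walk which slides along the boundary, and involve no conformal map. They are the barycentric coordinates of the current observable with respect to its two or three possible successors. Convergence holds for the driving functions, and for $\kappa<4$ also for the hulls in the Hausdorff metric. We do not prove convergence in the uniform metric on curves, nor the conjectures of \cite{KW,KMSW} on their particular models.

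The idea of defining a model by its martingale is due to Schramm and Sheffield \cite{SS}; Smirnov discusses it as a general method in \cite[\S5.3]{Sm2}. Links between oblique reflection and SLE are studied in \cite{D2}. We also use Fomin's total positivity theorem \cite{Fo} and the tilings of Brooks, Smith, Stone and Tutte \cite{BSST}. The passage from the martingale to the driving function follows \cite{LSW,Sm2}.

\section{Chordal SLE}

A hull is a bounded closed set $K\subset\overline\H$ such that $\H\setminus K$ is a simply connected domain. Let $g_K(z)=z+2t/z+\cdots$ be the normalized conformal map of $\H\setminus K$ onto $\H$; we call $t$ the capacity of $K$. If $K\subset\{|z|\le R\}$, then $t\le R^2/2$ and
\begin{equation}\label{hull}
|g_K(z)-z|\le3R,\qquad \Big|g_K(z)-z-\frac{2t}z\Big|\le\frac{CRt}{|z|^2},
\end{equation}
the second bound holding for $|z|\ge2R$ (see \cite[\S3.4]{L1}). Chordal $\SLE_\kappa$ is the family of hulls whose maps $G_t$ solve
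$$\partial_tG_t(z)=\frac2{G_t(z)-\sqrt\kappa B_t},\qquad G_0(z)=z,$$
where $B$ is a standard Brownian motion. For $\kappa\le4$ the hulls are the arcs $\gamma[0,t]$ of a simple curve which meets $\R$ only at $0$ \cite{RS}.

Fix $\kappa\ne4,8$. Constants may depend on $\kappa$. Put $\alpha=1-4/\kappa$, and define an integer $k\ge1$, an angle $\theta\in(0,\pi/2]$ and a phase $\omega$ by
$$\begin{array}{llll}
\text{if }\kappa<4:& 4/\kappa=k+2\theta/\pi,& &\omega=e^{-i\theta};\\[2pt]
\text{if }\kappa>4:& k=1,& \theta=\pi\,|4/\kappa-1/2|,&\omega=i.
\end{array}$$
We shall use the degenerate Schwarz--Christoffel map
$$F(z)=\omega(-z)^\alpha,\qquad \arg(-z)\in[-\pi,0].$$
By It\^o's formula, $F(G_t(z)-\sqrt\kappa B_t)$ is a local martingale. The map $F$ sends $\R_-$ into the line $\omega\R$. It sends $\R_+$ into $e^{i\theta}\R$ if $\kappa<8$, and into $e^{-i\theta}\R$ if $\kappa>8$.

\section{Lattice explorers}

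\subsection{Sliding walks}

A \emph{grid domain} is a bounded simply connected domain $\Omega$ whose boundary is a union of edges of the honeycomb lattice. Edges have length $1$, and slits are allowed. An \emph{end} is a pair formed by an edge lying in $\Omega$ and one of its extremities lying on $\partial\Omega$. The \emph{sites} are the vertices in $\Omega$ and the ends. They form a graph in which a vertex has three neighbors and an end $d$ has one, denoted by $d'$.

We draw this graph inside a Jordan curve which follows $\partial\Omega$ closely, with the ends on the curve. The ends are then cyclically ordered. The arc between two consecutive ends is a \emph{gap}; it runs along a single face.

In a \emph{marked domain}, the ends are divided into four intervals. In counterclockwise order these are the \emph{tip} $a_1,\dots,a_k$, the right side, the \emph{target} $b_k,\dots,b_1$, and the left side. Thus tip and target are both numbered from left to right. The marked domain is \emph{admissible} if $k$ disjoint paths of the graph join the target to the tip.

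Consider the following walk. From a vertex it moves to a uniformly chosen neighbor. The ends of the tip and target are absorbing. Each side is either absorbing or \emph{sliding} in a given direction:
\begin{center}
\begin{tabular}{c|c|c}
& left side & right side\\ \hline
$\kappa<4$ & slides to the target & slides to the target\\
$4<\kappa<8$ & absorbing & slides to the target\\
$\kappa>8$ & absorbing & slides to the tip
\end{tabular}
\end{center}
From an end $d$ of a sliding side, the walk moves to the next end $d^+$ in that direction with probability
$$r=\frac{\sin\theta}{\sin\theta+\sqrt3\cos\theta},$$
and to $d'$ otherwise. It is almost surely absorbed. A function $h$ is \emph{harmonic} if it has the mean value property at all non-absorbing sites. At a sliding end this reads
\begin{equation}\label{slide}
\sqrt3\cos\theta\,\big(h(d')-h(d)\big)+\sin\theta\,\big(h(d^+)-h(d)\big)=0.
\end{equation}
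We use the maximum principle in the following form: from any site $x$, some possible trajectory of the walk reaches an absorbing end while staying in $\{h\ge h(x)\}$.

We now attach an \emph{observable} $h$ to each marked domain, and describe one step of the explorer. The explorer is stopped as soon as tip and target can be joined by a curve in $\Omega$ of length at most $100k$.

\subsection{Case $\kappa>4$}

Write $a$ and $b$ for the tip and the target, and $d$ for the end of the right side next to $a$. The observable is
$$h(x)=\P_x(\text{the walk is absorbed at }b).$$
There are three moves.
\begin{itemize}
\item[L.] The end $a$ joins the right side, and the end preceding it becomes the tip.
\item[R.] (Only if $\kappa>8$.) The end $a$ joins the left side, and $d$ becomes the tip.
\item[G.] The closed edge $aa'$ is removed from $\Omega$, and we keep the component containing the target. The new ends, if any, are absorbing. The end preceding the right side becomes the tip.
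\end{itemize}
Let $h^L,h^R,h^G$ be the resulting observables.

Consider the functions $u$ on the sites of $\Omega$ which vanish on the left side, equal $1$ at $b$, and have the mean value property at all non-absorbing sites except possibly $d$. On this affine space put
$$\Phi(u)=\big(u(a),\ u(d)-(1-r)u(d')-r\,u(d^+)\big).$$
The only zero of $\Phi$ is $h$. Since observables are nonnegative,
$$\Phi(h^L)=(p,0),\qquad\Phi(h^R)=(0,-q),\qquad p,q\ge0.$$
We extend $h^G$ to an element of the same space, with
$$\Phi(h^G)=(-s,s'),\qquad s,s'\ge0.$$
\begin{itemize}
\item If $a'$ is a vertex, give it the value $0$. Give $a$ the value $-s$, where $s$ is the sum of $h^G$ over the two other neighbors of $a'$. Then $s'=0$ if $\kappa<8$, and $s'=rs$ if $\kappa>8$.
\item If $a'$ is on the right side, take $h-s\,\P_\cdot(\text{absorbed at }a)$, with $s\ge0$ chosen so that this function vanishes at $a'$. On the surviving sites it solves the problem defining $h^G$. Here $s'=0$.
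\item If $a'$ is on the left side, $h$ itself extends $h^G$, and $s=s'=0$.
\end{itemize}

So the origin lies in the convex hull of the available points $\Phi(h^G)$, $\Phi(h^L)$, $\Phi(h^R)$, and we use its barycentric coordinates as probabilities. More precisely, if $s=0$ we perform G. This happens whenever $h(a')=0$. If $s>0$, then $p>0$, because $p=0$ would give $h^L=h$ and then $h(a')=0$. If $s'>0$ and $q=0$, we perform R. In all other cases we choose G, L, R with probabilities proportional to
$$1,\qquad s/p,\qquad s'/q,$$
the last weight being $0$ if $s'=0$. In each case $\Phi$ has mean zero, so the new observable has mean $h$.

When R is forced, $h^R(d')=0$, so the next move is G. In every other case G has positive probability. There are finitely many states, so the explorer stops almost surely.

\subsection{Case $\kappa<4$}

Here $F$ has a singularity of order $k-1+2\theta/\pi$ at $0$, and the observable is a discrete multipole carried by the tip. Assume that the domain is admissible, and let
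$$M_{jl}=\P_{b_j'}(\text{the walk is absorbed at }a_l),\qquad1\le j,l\le k.$$

We recall Fomin's identity \cite{Fo}. Take a finite Markov chain, states $x_1,\dots,x_m$, and distinct absorbing states $y_1,\dots,y_m$. Then
$$\det\big(\P_{x_j}(\text{absorbed at }y_l)\big)=\sum_\sigma\operatorname{sgn}(\sigma)\,\P(E_\sigma).$$
Here $E_\sigma$ is the event that independent walks from the $x_j$ end at the $y_{\sigma(j)}$, each avoiding the loop erasures of the preceding ones.

Apply this to walks started from target ends $b_j$, with a forced first step to $b_j'$. Edges and gaps form a planar graph, so only the order-preserving permutation contributes. Hence all minors of $M$ are nonnegative, and admissibility gives $\det M>0$. There is therefore a unique harmonic function $h$ such that
\begin{equation}\label{data}
h(b_j)=0,\qquad h(b_j')=\beta_j:=(-1)^{j-1}\binom{k-1}{j-1},\qquad1\le j\le k.
\end{equation}
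This is the observable. By Cramer's rule,
\begin{equation}\label{alt}
(-1)^{l-1}h(a_l)\ge0,\qquad1\le l\le k.
\end{equation}

Let $\ell=\lceil k/2\rceil$. A path joins $a_\ell$ to the target, so $a_\ell'$ is a vertex as long as the explorer has not stopped. Remove the closed edge $a_\ell a_\ell'$ from $\Omega$. The end $a_\ell$ is replaced by two ends. In place of the tip we now have $e_0,\dots,e_k$, the new ends being $e_{\ell-1}$ and $e_\ell$. The target is still joined to $k$ of these by disjoint paths. There are two candidate moves.
\begin{itemize}
\item[L.] The tip is $e_0,\dots,e_{k-1}$, and $e_k$ joins the right side.
\item[R.] The tip is $e_1,\dots,e_k$, and $e_0$ joins the left side.
\end{itemize}

\medskip\noindent{\bf Both candidates are admissible.}
Put $\Phi(u)=(-1)^{\ell-1}\big(u(e_\ell)-u(e_{\ell-1})\big)$. We claim that
$$\Phi(h^L)\le0\le\Phi(h^R).$$
If $e_{\ell-1}$ and $e_\ell$ both belong to the new tip, the inequality follows from \eqref{alt}. The remaining cases are R with $k\le2$ and L with $k=1$; in both, $\ell=1$. There \eqref{alt} and the maximum principle show that $h^R$ is maximal at $e_1$, respectively that $h^L$ is maximal at $e_0$. This proves the claim.

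We choose L and R with probabilities proportional to $\Phi(h^R)$ and $-\Phi(h^L)$, or with equal probabilities if both vanish. The mean of the new observable then takes the same value at $e_{\ell-1}$ and $e_\ell$. Give this value to $a_\ell'$, and give $a_\ell$ the value which makes the function harmonic at $a'_\ell$. The result is harmonic in $\Omega$ and satisfies \eqref{data}, so it equals $h$.

\medskip\noindent{\bf Some candidate is not admissible.}
The step is then deterministic. Suppose that R is not admissible; otherwise use the mirror image of what follows. In our graph, edge-disjoint paths between ends are disjoint. By Menger's theorem, some set $A$ of sites contains $e_1,\dots,e_k$, contains no target end, and has at most $k-1$ edges leaving it. Take such a set of minimal cardinality, breaking ties by a fixed rule. Each component of $A$ then contains one of $e_1,\dots,e_k$.

At least $k-1$ of the $k$ disjoint paths end in $A$. So exactly $k-1$ edges leave $A$, one on each of these paths, and the last path avoids $A$ and ends at $e_0$. This last path separates $A$ from the left side.

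Remove from the domain the vertices of $A$ and the edges with both extremities in $A$, and keep the component containing the target. We lose the ends $e_1,\dots,e_k$. If $A$ meets the right side, we also lose the ends of that side up to the last one in $A$, since a path in $A$ joins this one to some $e_j$. In their place come the $k-1$ ends of the edges leaving $A$. Together with $e_0$, they form the new tip.

The new domain is admissible. Since slides lead away from the tip, the equations at the surviving sites are unchanged. So the new observable is the restriction of $h$, a new end taking the value of the vertex which it replaces.

\medskip
For $2\le\kappa<4$ we have $k=1$, and the explorer is a self-avoiding path whose dead ends are filled in. For $\kappa=2$ we have $r=1$, and the rule is the Laplacian description of loop-erased random walk.

\subsection{The scaling limit}

Let $\Omega_n$ and $h_n$ be the marked domain and the observable after $n$ steps. We have shown:

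\begin{Prop}\label{mart}
If a vertex $x$ survives every possible outcome of step $n+1$, then $\E(h_{n+1}(x)\mid\Omega_0,\dots,\Omega_n)=h_n(x)$.
\end{Prop}

Let $\varphi$ map $\Omega_0$ conformally onto $\H$, with $a_1\mapsto0$ and $b_1\mapsto\infty$. As in \cite{SS}, we keep the lattice fixed and measure the size of the domain by
$$\rho=\operatorname{dist}\big(\varphi^{-1}(i),\partial\Omega_0\big).$$
Let $K_n$ be the closure of $\H\setminus\varphi(\Omega_n)$, let $t_n$ be its capacity, and put $g_n=g_{K_n}$. Let $W_n$ be the image under $g_n\circ\varphi$ of the first end of the tip of $\Omega_n$.

\begin{Thm}\label{main}
Let $\kappa>0$, $\kappa\ne4,8$, and $T>0$. Consider any sequence of admissible marked domains with $\rho\to\infty$. With probability tending to $1$, $t_n$ exceeds $T$ before the explorer stops. The explorers can be coupled with standard Brownian motions $B$ so that
$$\max_{n:\ t_n\le T}\Big(|W_n-\sqrt\kappa B_{t_n}|+(t_{n+1}-t_n)\Big)\longrightarrow0\quad\text{in probability.}$$
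\end{Thm}

No regularity of the boundary is assumed. The proof occupies the next three sections.

\section{Tilings with straight sides}

Let $h$ be a multiple of the observable of a marked domain. Its conjugate $v$ is defined on faces, up to a constant, by
$$v(\xi_{\rm left})-v(\xi_{\rm right})=\sqrt3\,\big(h(y)-h(x)\big),$$
where $\xi_{\rm left},\xi_{\rm right}$ border the oriented edge $xy$. The factor $\sqrt3$ is the length of a dual edge. For a site $x$ of a face $\xi$, put $H=h(x)+iv(\xi)$.

On a sliding side, let $\xi_d$ be the face behind the end $d$ with respect to the direction of sliding. The two faces bordering the edge of $d$ are $\xi_d$ and $\xi_{d^+}$. If $\theta<\pi/2$, then \eqref{slide} becomes
\begin{equation}\label{line}
v(\xi_{d^+})-v(\xi_d)=\pm\tan\theta\,\big(h(d^+)-h(d)\big),
\end{equation}
with the sign $+$ for counterclockwise slides. So the points $P_d=h(d)+iv(\xi_d)$ lie on a line of direction $e^{\pm i\theta}$. On an absorbing side, or if $\theta=\pi/2$, we have $h=0$. We call such a side \emph{Dirichlet}; its line is the imaginary axis. In all cases the lines of the left and right sides are parallel to $F(\R_-)$ and $F(\R_+)$.

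To each edge, attach the rectangle whose corners are the four values of $H$ around it. To each gap $(d,d^+)$ of a non-Dirichlet side, attach the triangle with vertices $P_d$, $P_{d^+}$ and $h(d)+iv(\xi_{d^+})$. These are the \emph{tiles}. Each is a point or is similar to one of two fixed convex shapes.

Add up the counterclockwise boundaries of the rectangles. The vertical sides cancel around each vertex. The horizontal sides cancel around each face, except along gaps. What remains is the staircase traced by $H$ along the boundary, with a vertical step for each end and a horizontal step for each gap.

Now add the counterclockwise boundaries of the triangles. For a counterclockwise slide, the staircase goes from $P_d$ to $P_{d^+}$ first vertically and then horizontally, and the line has positive slope. These two steps run clockwise around the triangle, whatever the sign of $h(d^+)-h(d)$. They are therefore replaced by the segment from $P_d$ to $P_{d^+}$. Clockwise slides are symmetric.

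After cancellation along the two lines, we are left with a closed polygon with at most $4k+4$ segments. Its winding number around a generic point is the number of tiles containing this point. Hence:

\begin{Lem}\label{val}
Almost every point of the plane lies in at most $4k+4$ tiles.
\end{Lem}

\section{Convergence of the observable}

Consider a sequence of marked domains $\Omega$ (admissible if $\kappa<4$) and maps $\varphi$ as above, with $\rho\to\infty$. We pass to subsequences freely, and identify sites and faces with their images in $\overline\H$. We write $H(z)$ for any value of $H$ on a face whose closure contains $z$. Let $S_s=\{z\in\overline\H:|z|=s\}$. An \emph{annulus} is a set $\{z\in\overline\H:s_1\le|z|\le s_2\}$ with $0<s_1<s_2$. Let $D$ be the closed hyperbolic disc of radius $1$ about $i$.

\subsection{Length and area}

By Wolff's lemma \cite[\S2.2]{Po}, connected subsets of $\Omega$ of bounded diameter have images of spherical diameter $o(1)$, uniformly. In particular the whole tip tends to $0$ and the whole target to $\infty$. Let $\sigma_\xi$ be the diameter of the image of the face $\xi$. For compact $E\subset\overline\H$,
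\begin{equation}\label{mesh}
\max_{\xi\cap E\ne\emptyset}\sigma_\xi=o(1),\qquad\sum_{\xi\cap E\ne\emptyset}\sigma_\xi^2\le C\area(E)+o(1).
\end{equation}
To prove the second bound, intersect $\Omega$ with the disc of radius $3$ about the center of $\xi$, and let $N_\xi$ be the component containing $\xi$. A concentric circle of radius between $2$ and $3$ either lies in $N_\xi$, or contains a crosscut in $N_\xi$ separating $\xi$ from $\varphi^{-1}(i)$. The image of this circle or crosscut has length at least $\sigma_\xi$. Integrating over the radius and using Cauchy--Schwarz gives $\sigma_\xi^2\le C\area\varphi(N_\xi)$. The sets $\varphi(N_\xi)$ have bounded overlap and lie within $o(1)$ of $E$, and the bound follows.

Let $(\Gamma_s)$ be a family of arcs, or connected finite unions of arcs, in $E$. Suppose that a set of diameter $\sigma$ meets $\Gamma_s$ only for a set of parameters of measure at most $C\sigma$. Suppose also that $0\notin E$. Then two consecutive values of $H$ around a face meeting $E$ are equal or lie in a common tile, and adjacent faces share a tile. So for any continuous function $U$,
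\begin{equation}\label{la}
\int\osc_{\Gamma_s}(U\circ H)\,ds\le C\sum_{\xi\cap E\ne\emptyset}\sigma_\xi\sum_{Q}\osc_QU,
\end{equation}
where $Q$ ranges over the tiles of the edges and gaps of $\xi$.

The \emph{energy} of $H$ in $E$ is the sum of $(\diam Q)^2$ over the tiles of the faces meeting $E$. If the energy is bounded, then \eqref{mesh}, \eqref{la} and Cauchy--Schwarz give
\begin{equation}\label{la2}
\int\osc_{\Gamma_s}H\,ds\le C\sqrt{\area(E)}+o(1).
\end{equation}

The first step of the next proof is a discrete form of the classical growth estimate for multivalent functions \cite{Ha}.

\begin{Lem}\label{comp}
Let $h$ be a multiple of the observable, with $|H|\le1$ on $D$. Then $h$ and the energy are bounded in each annulus. Along a subsequence, $H$ converges locally uniformly in $\H$ to a function
\begin{equation}\label{series}
f(z)=w_0+\omega\sum_jc_j(-z)^{\alpha+j}.
\end{equation}
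The sum is over finitely many integers, the $c_j$ are real, and $w_0$ lies on the limits of the two lines. If $\Re f$ is bounded near $0$ (resp.\ $\infty$), no negative (resp.\ positive) exponent occurs.
\end{Lem}

\begin{proof}
\emph{Bound on $h$.} Let $\varepsilon\le1/2$, and suppose that $|h(x)|=e^L>1$ at a site with $\varepsilon\le|x|\le1/\varepsilon$. By the maximum principle, a path on which $|h|\ge e^L$ joins $x$ to the tip or to the target. Assume that it goes to the tip; otherwise apply $z\mapsto-1/z$. For $\varepsilon/4<s<\varepsilon/2$, let $\Gamma_s$ be the union of $S_s$ and the vertical segment from $S_s$ to $s/2+i$. It meets both the path and $D$. So with $U(w)=\min(\log^+|w|,L)$, the left side of \eqref{la} equals $\varepsilon L/4$.

Suppose that a tile $Q$ meets the circles of radii $r_1<r_2$ about $0$. By convexity it contains, between these circles, a homothetic copy of itself of diameter $(r_2-r_1)/2$. Put $o_Q=\osc_QU$, and apply this to successive circles with $r_2\le er_1$. We get
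$$\min(o_Q,o_Q^2)\le C\int_{Q\cap\{1<|w|<e^L\}}|w|^{-2}\,d^2w.$$
By Lemma \ref{val}, $\sum_Q\min(o_Q,o_Q^2)\le CL$. In \eqref{la}, use Cauchy--Schwarz for the tiles with $o_Q\le1$, and the first bound of \eqref{mesh} for the others. This yields
$$\varepsilon L/4\le C\sqrt L+o(1)L.$$
So for large $\rho$, $L$ is bounded by a constant depending only on $\varepsilon$.

\emph{Energy.} Let $\eta$ be a Lipschitz function of $|z|$, equal to $1$ near the given annulus and supported in a larger one. Multiply the harmonicity equations by $\eta^2h$ and sum. With $\mu=\tan\theta/\sqrt3$, we get
\begin{multline*}
\sum_{xy}\big((\eta h)(x)-(\eta h)(y)\big)^2+\sum_d\frac\mu2\,\eta(d)^2\big(h(d)-h(d^+)\big)^2\\
=\sum_{xy}h(x)h(y)\big(\eta(x)-\eta(y)\big)^2+\sum_d\frac\mu2\,\eta(d)^2\big(h(d^+)^2-h(d)^2\big),
\end{multline*}
where $xy$ ranges over edges and $d$ over the ends of non-Dirichlet sides. The first sum on the right is bounded by \eqref{mesh} and the bound on $h$. The second is bounded after summation by parts, because $|z|$ is monotone along each side. This bounds the energy.

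\emph{The limit.} After translation and division by $\rho$, the maps $\varphi^{-1}$ converge along a subsequence to a univalent map. Locally bounded discrete harmonic functions on lattices of vanishing mesh have a subsequence which converges locally uniformly, with its discrete gradients, to a harmonic function \cite[\S3]{CS}. So $H$ converges locally uniformly to a holomorphic function $f$.

Let $\Lambda(w)=c$ be the equation of the line of the right side, where $\Lambda$ is a fixed real linear form. Let $I\subset(0,\infty)$ be a compact interval, and apply \eqref{la2} to the segments $[x,x+iy]$, $x\in I$. Each of them starts in a face where some value of $H$ lies on the line. It follows that $c$ stays bounded, and that in the limit
$$\int_I|\Lambda(f(x+iy))-c|\,dx\le C\sqrt y.$$
By the reflection principle, $f$ extends analytically across $\R_+$ and maps it into the limiting line. The same holds on $\R_-$.

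The two lines have a common point $w_0$. Indeed they are parallel only if $\theta=\pi/2$, and then both are the imaginary axis. The function $(f-w_0)/F$ is real on $\R\setminus\{0\}$, so it has a Laurent expansion in $\C\setminus\{0\}$ with real coefficients.

\emph{The exponents.} Suppose that $\Re f=O(|z|^{-p})$ near $0$, with $p\ge0$. Then $|f'(z)|\le C|z|^{-p}/\Im z$, so the mean of $|f|$ on $S_s$ is $O(s^{-p}\log(1/s))$. Hence no exponent smaller than $-p$ occurs. The same argument applies at $\infty$. It remains to show that $\Re f$ grows at most polynomially.

The first step, applied to $\varphi/\lambda$ for any fixed $\lambda>0$, gives
$$\sup_{\lambda/8\le|z|\le8\lambda}|\Re f|\le C\sup_{\lambda D}|f|,$$
with $C$ independent of $\lambda$. By interior gradient estimates, the suprema of $|f|$ on $2\lambda D$ and $\lambda D/2$ are then at most $C\sup_{\lambda D}|f|$. Iterating gives polynomial growth at $0$ and $\infty$.
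\end{proof}

\subsection{Level lines}

Assume here that $\kappa<4$. Normalize $v$ to vanish on the face between $b_1$ and the left side. The next lemma carries the condition \eqref{data} from the lattice scale to the limit.

\begin{Lem}\label{level}
Let $h$ be harmonic in $\{|z|\ge R_0\}$ and satisfy \eqref{data} up to a positive factor. Suppose that $H$ has bounded energy in each annulus of $\{|z|>R_0\}$, and converges locally uniformly in $\H\cap\{|z|>R_0\}$ to a function $f$ which is continuous up to $\R$. Then:
\begin{enumerate}
\item[(i)] there are arbitrarily large $s$ such that $S_s$ contains points $z_1,\dots,z_k$, weakly ordered from left to right, with $(-1)^{j-1}f(z_j)\in[0,\infty)$;
\item[(ii)] if $f(z)=\omega(-z)^{-2\theta/\pi-m}\chi(1/z)$, where $m\ge0$ is an integer and $\chi$ is analytic at $0$ with $\chi(0)\in\R\setminus\{0\}$, then $m\ge k-1$; and if $m=k-1$, then $\chi(0)>0$.
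\end{enumerate}
\end{Lem}

\begin{proof}
Let $\lambda>0$ be the factor. On the face following $b_j$ from left to right, $v$ equals $\sqrt3\lambda(\beta_1+\dots+\beta_j)$. For $k\ge2$ these numbers alternate in sign, and the last one vanishes. So for every $k$ we can choose $\tau_j$ strictly between the values of $v$ on the two sides of the edge of $b_j$, as close to $0$ as we wish, and different from all values of $v$.

Starting from $b_j$, follow the edges which separate the faces with $v>\tau_j$ from those with $v<\tau_j$. At each vertex the continuation is unique. Along this path $(-1)^{j-1}h$ increases strictly. So the path has no cycle, and it cannot end at the target or on a Dirichlet side.

Suppose that it ends at an end $d$ of another side before leaving $\{|z|\ge R_0\}$, and that $j$ is odd. Then $h(d)>h(d')$, so \eqref{slide} gives $h(d^+)>h(d)\ge\lambda$. By \eqref{line}, the values $v(\xi_d)$ and $v(\xi_{d^+})$ are both at most $-\lambda\tan\theta$ (left side), or both at least $\lambda\tan\theta$ (right side). This is impossible, since $\tau_j$ lies between them. If $j$ is even, then $k\ge2$, both lines pass through $0$, and the same argument applies to $-h$.

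So all $k$ paths cross $S_s$ for $s>R_0$. Consecutive paths are disjoint, since $h$ has opposite signs on them. Their first points on $S_s$ are therefore ordered from left to right.

Fix $R>R_0$. Apply \eqref{la2} to the two arcs of $S_s\cap\{\Im z\le y\}$, for $R<s<2R$, and let $y\to0$ slowly. We obtain radii $s\in(R,2R)$ such that $H-f\to0$ uniformly on $S_s$. The tile of the edge by which the $j$-th path reaches $S_s$ meets the half-line $\{\Im w=\tau_j,\ (-1)^{j-1}\Re w\ge0\}$. Taking $\tau_j\to0$ and passing to the limit proves (i).

In (ii), traverse a large semicircle from left to right. The argument of $f/\chi(0)$ increases strictly, from nearly $-\theta$ to nearly $\theta+m\pi$. So $f$ is real at exactly $m+1$ points, with alternating signs, the first sign being that of $\chi(0)$. Compare with (i).
\end{proof}

\subsection{Identification of the limit}

Let $f$ be a limit given by Lemma \ref{comp}, for positive multiples of the observable.

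\begin{itemize}
\item {\bf Case $\kappa>4$}

Normalize $v$ to vanish at $i$. Here $0<\alpha<1$ and $\Re w_0=0$. The function $h$ vanishes at all absorbing ends except $b$. By the maximum principle $\Re f$ is bounded near $0$, so $c_j=0$ for $j<0$. For $j\ge1$, the real part of $i(-z)^{\alpha+j}$ changes sign in $\H$. Since $\Re f\ge0$, such a term cannot dominate at $\infty$. So $\Re f=c\,\Re F$ for some $c\ge0$, and $f=0$ if $c=0$.

\item {\bf Case $\kappa<4$}

Normalize $v$ as in Lemma \ref{level}, so that the left line is $\omega\R$. By the maximum principle $\Re f$ is bounded near $\infty$. If a term of exponent $0$ occurs, include it in $w_0$. Then $f(\infty)=w_0\in\omega\R$. By Lemma \ref{level}(i), $w_0$ is real, so $w_0=0$. Thus $f$ is a finite real combination of the functions $\omega(-z)^{-2\theta/\pi-m}$, $m\ge0$. By Lemma \ref{level}(ii), only indices $m\ge k-1$ occur.

Suppose that $f\ne0$, and let $m$ be the largest index which occurs. There are $m+1$ rays in $\H$ along which $\Re f$ tends alternately to $+\infty$ and $-\infty$ at $0$. Choose $s$ so that $\Re f$ has these signs on the rays for $|z|\le2s$. Let $M_0$ bound $|h|$ on $\{s/2\le|z|\le2s\}$.

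Follow each ray inwards by a lattice path, from radius $2s$ to a fixed radius where $|\Re f|>M_0+1$. By the maximum principle, continue it to an absorbing end, keeping $|h|>M_0$ and the same sign. The continuation cannot cross $S_s$, so it ends in the tip. Consecutive paths have opposite signs, hence are disjoint. By planarity, applied to their parts after the last crossing of $S_s$, their $m+1$ endpoints are strictly ordered. So $m+1\le k$.

Hence $f=cF$, with $c\ge0$ by Lemma \ref{level}(ii).
\end{itemize}

It remains to see that the constant $c$ does not change as the explorer advances. Put $\varphi_n=g_n\circ\varphi-W_n$. Say that the first $n$ steps are \emph{$R$-confined} if $K_n$, and the images under $\varphi$ of all tips up to time $n$, lie in $\{|z|\le R\}$. Then $|W_n|\le4R$ and $|\varphi_n-\varphi|\le7R$, by \eqref{hull}. For $R\ge1$, the points $\varphi_n^{-1}(i)$ and $\varphi^{-1}(10iR)$ are at bounded hyperbolic distance in $\Omega_n$. By Koebe's theorem, the size of $(\Omega_n,\varphi_n)$ is therefore at least $c(R)\rho$.

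\begin{Prop}\label{conv}
Fix $R\ge1$ and a compact set $E\subset\H\cap\{|z|>8R\}$. There are constants $Z$, depending only on the admissible initial domain and on $\varphi$, such that
$$Z\,h_n(x)-\Re F(\varphi_n(x))\longrightarrow0\qquad\text{as }\rho\to\infty,$$
uniformly over all $R$-confined sequences of $n$ steps and all vertices $x$ with $\varphi(x)\in E$.
\end{Prop}

\begin{proof}
Choose such a sequence of steps for each initial domain. Let $J$ be the larger of $\sup_D|H_0\circ\varphi^{-1}|$ and $\sup_D|H_n\circ\varphi_n^{-1}|$.

The function $h_0$ does not vanish identically on $\{1/2\le|z|\le2\}$. This follows from admissibility if $\kappa>4$, and from \eqref{data} and the maximum principle if $\kappa<4$. So $J>0$ for large $\rho$; otherwise Lemma \ref{comp} would apply to arbitrarily large multiples of $h_0$.

Along a subsequence, $h_0/J$ and $h_n/J$ converge in their respective coordinates to $c\,\Re F$ and $c'\,\Re F$, where $c,c'$ are not both zero. Also $g_n-W_n$ converges on $\{|z|>R\}$ to an analytic function $\psi(z)=z+O(1)$. Outside a fixed half-disc, $h_0$ and $h_n$ satisfy the same equations. We show that $c=c'$.

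If $\kappa>4$, then $h_0-h_n$ vanishes at all absorbing ends outside this half-disc. By the maximum principle, $\Re(cF-c'F\circ\psi)$ is bounded near $\infty$. Since $\alpha>0$, this forces $c=c'$.

If $\kappa<4$, Lemma \ref{level} applies to $(\lambda h_0+(1-\lambda)h_n)/J$ for every real $\lambda$. The limit is
$$\lambda cF+(1-\lambda)c'F\circ\psi=\big(\lambda c+(1-\lambda)c'+O(1/z)\big)F.$$
By part (ii) of that lemma, $\lambda c+(1-\lambda)c'\ge0$ for all real $\lambda$. So $c=c'$.

Finally, fix $z_*\in\H$ with $\Re F(z_*)\ne0$, and let $x_*$ be a vertex nearest to $\varphi^{-1}(z_*)$. Take $Z=\Re F(z_*)/h_0(x_*)$. The convergence then holds along a subsequence of any sequence, which proves the proposition.
\end{proof}

\section{The driving process}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $R\ge1$. Let $N$ be the first time at which the explorer stops or is no longer $R$-confined. For large $\rho$ it cannot stop while $R$-confined, by Wolff's lemma.

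\emph{The steps are small.} Let $n<N$. On each side of $\Omega_{n+1}$, take the end nearest to the tip among those which were already on that side in $\Omega_n$. At most $k+1$ ends lie between these two. Following $\partial\Omega_{n+1}$ from one to the other gives a crosscut of $\Omega_n$ of bounded length. It passes next to the old tip, and it separates both tips and the removed set from the target. By Wolff's lemma its image under $\varphi_n$ lies within $o(1)$ of $0$.

By \eqref{hull}, the increments of $W_n$ and $t_n$ are therefore uniformly $o(1)$, and the first $N$ steps are $10R$-confined. Moreover,
\begin{equation}\label{euler}
g_{n+1}(z)-g_n(z)=\frac{2(t_{n+1}-t_n)}{g_n(z)-W_n}\,(1+o(1))
\end{equation}
as long as $|g_n(z)-W_n|$ is bounded away from $0$.

\emph{Two martingales.} Stop all processes at $N$. By Propositions \ref{mart} and \ref{conv}, for each fixed $z\in\H$ with $|z|>80R$, the process $\Re F(g_n(z)-W_n)$ is uniformly within $o(1)$ of a martingale. By \eqref{hull},
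$$F(g_n(z)-W_n)=F(z)\Big(1-\frac{\alpha W_n}z-\frac{2\alpha}\kappa\,\frac{W_n^2-\kappa t_n}{z^2}+O(|z|^{-3})\Big),$$
with a constant depending only on $R$. Let $z\to\infty$ slowly along a ray where $\Re(F(z)/z)\ne0$. We find that $W_n$ is uniformly within $o(1)$ of a martingale $X_n$. Using this and a ray where $\Re(F(z)/z^2)\ne0$, we find that $W_n^2-\kappa t_n$ is also uniformly within $o(1)$ of a martingale.

\emph{Brownian motion.} The martingale $X$ is bounded and has increments $o(1)$. Let $V$ be its predictable quadratic variation, so that $\E V_N=O(1)$. Then $V_n-\kappa t_n$ is uniformly within $o(1)$ of a martingale $Y_n$.

Fix $\delta>0$, and cut $[0,N]$ each time $V_n+\kappa t_n$ has increased by $\delta$. The expected number of pieces is $O(1/\delta)$, and on each piece $Y$ changes by at most $\delta+o(1)$. So $\limsup\E(Y_N-Y_0)^2\le C\delta$. By Doob's inequality, $\max_n|V_n-\kappa t_n|\to0$ in probability.

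By Skorokhod embedding, $X_n-X_0=\tilde B(\tau_n)$ for a Brownian motion $\tilde B$. Here $\tau_n-V_n$ is a martingale whose variance is at most $C\sum_n\E(X_{n+1}-X_n)^4=o(1)$. With $\sqrt\kappa B_t=\tilde B(\kappa t)$, we get
$$\max_{n\le N}|W_n-\sqrt\kappa B_{t_n}|\to0\quad\text{in probability.}$$

\emph{Removing the confinement.} Suppose that $t_N\le T$ and $\max_{n\le N}|W_n|\le A$. By induction on \eqref{euler}, a point with $|z|\ge A+3T+1$ moves by at most $3T$, and stays at distance at least $1$ from $W_n$. So it lies in no hull and is not the image of a tip. For $R>A+3T+2$ this contradicts the definition of $N$. Hence $\limsup_{\rho\to\infty}\P(t_N\le T)$ tends to $0$ as $R\to\infty$, and a diagonal argument concludes the proof.
\end{proof}

\begin{Cor}
Fix $t\in(0,T]$, and let $n$ be the last step with $t_n\le t$. In the above coupling, $g_n^{-1}\to G_t^{-1}$ locally uniformly in $\H$, in probability. If $\kappa<4$, then also $K_n\to\gamma[0,t]$ in the Hausdorff metric, in probability.
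\end{Cor}

\begin{proof}
We may use a single Brownian motion and assume almost sure convergence. By \eqref{euler} and Gronwall's lemma, any compact set of points not swallowed by the SLE at time $t$ is eventually disjoint from $K_n$, and $g_n\to G_t$ uniformly on it. Since $G_t$ is onto $\H$, the inverses converge.

For $\kappa<4$ we argue as in \cite[\S5]{SS}. Any Hausdorff limit $K$ of the $K_n$ is contained in $\gamma[0,t]$, and $K\cup\R$ is connected. So $K=\gamma[0,t']$ for some $t'\le t$. Since $t_n\to t$, comparing capacities gives $t'=t$.
\end{proof}

\section{A related conjecture}

The successive tips of the explorer form a path with bounded steps. Convergence of the driving function does not rule out long excursions of this path into thin fjords. Excluding them requires a crossing estimate which we have not proved.

\begin{Conj}
For every $\kappa\ne4,8$, the image under $\varphi$ of the path of the tip converges in law to the $\SLE_\kappa$ trace, uniformly in the spherical metric up to reparametrization.
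\end{Conj}

\end{document}
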